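\documentclass{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newcommand{\thmlabel}{}
\newtheorem*{genthm}{\thmlabel}
\newenvironment{namedthm}[1]{\renewcommand{\thmlabel}{#1}\begin{genthm}}{\end{genthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corol}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newcommand{\OR}{\operatorname{OR}}
\newcommand{\opt}{\operatorname{opt}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Hub}{\operatorname{Hub}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}

\title[Graphs that can be ordered effectively]{Graphs that can be ordered effectively: bounded treewidth and the universal travelling salesman problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{universal travelling salesman problem, treewidth, graph minors, order ratio function, virtually free groups}

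\begin{document}

\begin{abstract}
We prove that every graph of treewidth at most $k$, with arbitrary edge lengths, has an order on its vertices which visits each subset along a path at most $C(k)$ times longer than the optimal one. The best previous bound was logarithmic in the number of points. As a consequence, a minor-closed class of graphs has universal travelling salesman tours of constant competitive ratio if and only if it excludes a planar graph.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M,d)$ be a metric space with a total order $T$. For a finite subset $X=\{x_1<_T\dots<_T x_n\}$ put
$$
l_T(X)=d(x_1,x_2)+\dots+d(x_{n-1},x_n),
$$
and let $l_{\opt}(X)$ be the minimum of the same sum over all enumerations of $X$.

\begin{definition}[\cite{EM1}]
The \emph{order ratio function} $\OR_{M,T}(n)$ is the supremum of $l_T(X)/l_{\opt}(X)$ over subsets with $2\le \#X\le n+1$.
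\end{definition}

The \emph{universal travelling salesman problem}, which goes back to Platzman and Bartholdi \cite{PB}, asks for one order that keeps this ratio small. Every $n$-point space has an order of ratio $O(\log^2 n)$ \cite{GHR}. A logarithmic bound holds for the plane \cite{PB}, for doubling spaces \cite{JLNRS} and for spaces of finite Assouad--Nagata dimension \cite{EM2}. On the other hand, Hajiaghayi, Kleinberg and Leighton \cite{HKL} showed that the ratio of the best order on the $n\times n$ grid tends to infinity with $n$.

We are interested in spaces where the ratio is bounded. Schalekamp and Shmoys \cite{SS} obtained the bound $2$ for trees. Erschler and Mitrofanov \cite{EM1} proved boundedness for hyperbolic graphs of bounded degree with unit edges, for cactus graphs, and for several copies of a tree glued along a subset. The last two families have bounded treewidth. For general weighted $n$-vertex graphs of treewidth $k$, the best known bound is $k^{O(1)}\log n$, due to Filtser et al.\ \cite{F+}. We remove the dependence on $n$.

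\begin{namedthm}{Theorem A}(= Thm \ref{thm:main})
For every $k$ there is $C(k)$ with the following property. Let $M$ be the vertex set of a connected graph of treewidth at most $k$, with the shortest path metric defined by arbitrary positive edge lengths. Then $M$ has an order $T$ such that $\OR_{M,T}(n)\le C(k)$ for all $n$.
\end{namedthm}

There is no assumption on degrees or on ratios of edge lengths. The theorem shows that grid minors are the only obstruction to a bounded ratio.

\begin{namedthm}{Theorem B}(= Thm \ref{thm:classes})
A class of finite graphs admits orders of uniformly bounded ratio for all choices of edge lengths if and only if it has bounded treewidth. A minor-closed class has this property if and only if it excludes some planar graph.
\end{namedthm}

For groups this gives a characterization of virtual freeness. All hyperbolic groups can be ordered with bounded ratio in the word metric \cite{EM1}. The bound can be made uniform over all lengths of the edges of the Cayley graph exactly when the group is virtually free (Corollary \ref{cor:groups}).

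Universal tours are usually obtained by walking around a universal Steiner tree. This cannot give Theorem A through a bound for the tree: already on series-parallel graphs such trees lose a logarithmic factor \cite{IW,JLNRS}. Our order is hierarchical as well, but it is designed to lose nothing at most scales. Each cell is cut by \emph{walls}, which are close to level sets of a Lipschitz \emph{height}, so that a path along which the height increases is visited monotonically.

Two difficulties arise. First, the height must be changed where some path is horizontal, and these changes must rarely disturb other paths. Second, walls made from different heights accumulate and must be merged, without spoiling monotonicity. In both places treewidth enters through the fact that paths leave a typical ball in one of at most $k$ directions (Lemma \ref{le:hubs}). We make no attempt to optimize $C(k)$.

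Several ideas come from elsewhere. Summing over bad locations and scales is the method of Jones \cite{Jones} and David and Semmes \cite{DS}; see \cite{Schul} for metric spaces. Height functions on Laakso-type spaces appear in the work of Cheeger and Kleiner \cite{CK}. Our flattening of walls is akin to the width functions of Alberti, Cs\"ornyei and Preiss \cite{ACP}, and the rule for renewing heights resembles the synchronizer of Awerbuch \cite{Aw}.

\subsection{Plan of the paper}
Section \ref{sec:prelim} contains three preliminary lemmas and fixes the constants. In Section \ref{sec:straight} we reduce the problem to almost geodesic paths. Heights are constructed in Section \ref{sec:heights}, walls in Section \ref{sec:walls}, and the order in Section \ref{sec:order}. In Section \ref{sec:jumps} we estimate the cost of this order along an almost geodesic path. Theorems A and B are deduced in Section \ref{sec:final}.

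\section{Preliminaries and basic properties}\label{sec:prelim}

Until Section \ref{sec:final}, $G$ is a finite connected graph of treewidth at most $k$, $k\ge2$, with edges of length $1$. Its vertex set is $V$, and $B(x,r)$ is a closed ball. The letter $C$ and the word ``bounded'' refer to constants depending only on $k$.

We use the existence of sparse partitions in the following form.

\begin{lemma}[\cite{F+}]\label{le:partition}
There are integers $C_0,n_0$, depending only on $k$, such that for every $r>0$ there is a partition $\mathcal P(r)$ of $V$ into parts of diameter at most $C_0r$, with every ball of radius $3r$ meeting at most $n_0$ parts.
\end{lemma}

We fix these partitions. We also fix an elimination tree of a chordal completion of $G$ with cliques of size at most $k+1$. This is a rooted tree on $V$ with two standard properties. Every connected set of vertices of $G$ has a \emph{top}, that is, an element which is an ancestor of all the others. For every $a\in V$, the set $V_a$ formed by $a$ and its descendants has at most $k$ neighbours in $V\setminus V_a$; we denote the set of these neighbours by $\partial a$.

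Put $\Hub(x,r)=\partial a$, where $a$ is the top of $B(x,r)$. The elements of this set, the \emph{hubs}, are at distance greater than $r$ from $x$.

\begin{lemma}[Connected sets pass through hubs]\label{le:hubs}
For every connected $Y\subset V$ there is a set $\Sigma(Y)$ of at most $k+1$ vertices such that, if $B(x,r)$ meets $Y$ and misses $\Sigma(Y)$, then $Y$ meets $\Hub(x,r)$.
\end{lemma}
\begin{proof}
Let $z$ be the top of $Y$ and put $\Sigma(Y)=\{z\}\cup\partial z$. The ball is connected, meets $V_z$ and misses $\Sigma(Y)$. Hence its top $a$ is a proper descendant of $z$. Now $Y$ meets $V_a$ and contains $z\notin V_a$, so it meets $\partial a$.
\end{proof}

Given an integer $\Lambda\ge2$, call a family of $\Lambda$-adic intervals a \emph{tree} if it has a largest element, its \emph{top}, and contains all $\Lambda$-adic intervals between any of its elements and the top.

\begin{lemma}[Stopping for Lipschitz functions]\label{le:stops}
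Let $f:\mathbb R\to\mathbb R$ be $1$-Lipschitz, let $I_0$ be a $\Lambda$-adic interval and let $\theta>0$. One can choose $\Lambda$-adic subintervals of $I_0$, called stops, which include $I_0$ and have total length at most $C(\Lambda,\theta)|I_0|$, so that the following holds. Every maximal tree of remaining subintervals has a slope $\alpha$ with
$$|f(t')-f(t)-\alpha(t'-t)|\le\theta|I|$$
for all $I$ in this tree and all $t,t'\in3I$.
\end{lemma}
\begin{proof}
Put $\theta'=\theta/20$. Select $I_0$, and inside each selected interval select the maximal ones on which the mean slope of $f$ differs from that of the selected interval by more than $\theta'$. By orthogonality of martingale differences, the selected intervals have total length at most $(1+\theta'^{-2})|I_0|$.

Add all $I\subset I_0$ such that $f$ is not within $\theta'|I|$ of an affine function on $3I$. By Jones' theorem \cite{Jones}, a connected planar set $\Gamma$ satisfies $\sum_Q\beta_\Gamma(3Q)^2\diam Q\le{\rm Const}\cdot{\rm length}(\Gamma)$. Here $Q$ runs over dyadic squares and $\beta_\Gamma(3Q)$ is the relative width of the thinnest strip containing $\Gamma\cap3Q$. Applied to the graph of $f$ over $3I_0$, this bounds the total length of the added intervals. For $\alpha$ take the mean slope on the last selected interval above the tree.
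\end{proof}

\subsection{Constants and scales}
Put
$$
m=kn_0+1,\quad n_1=\sum_{s=0}^m(4kn_0)^s,\quad n_2=(2k+1)n_1+1,\quad C_1=8(C_0+2).
$$
Define the numbers
$$
1=c_{0,1}>\dots>c_{0,n_2}>\eta_1>c_{1,1}>\dots>c_{1,n_2}>\eta_2>\dots>c_{m,n_2}=c_*
$$
by requiring each to be $10^6C_1$ times the next. Fix an integer $N\ge10^4(k+1)C_1^2/c_*$.

Next take a large integer $K$. To each \emph{level} $j\ge0$ we attach ten scales
$$
R_j>\lambda_j>H_j>D_j>b_j>\delta_j>q_j>w_j>\sigma_j>\rho_j>R_{j+1},
$$
each $K$ times the next. We normalize them by $R_{J+4}=1$, where $J$ is large enough that $\rho_0\ge\diam G$. We will use without comment that a scale, multiplied by a number depending only on the constants chosen before $K$, is smaller than the preceding scale. This is the only requirement on $K$. Finally, $\eps>0$ is sufficiently small in terms of $K$. Apart from $J$, all these constants depend only on $k$.

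\section{Reduction to straight paths}\label{sec:straight}

Paths are parametrized by length and may repeat vertices. The \emph{defect} of a path is its length minus the distance between its ends. A path of length $\ell$ is \emph{straight} if, for each integer $\lambda\in[1,\ell]$, it can be cut into pieces of length between $\lambda$ and $5\lambda$, each of defect at most $\eps$ times its length.

For a pair of vertices $e=(y,z)$ put $|e|=d(y,z)$. We say that $e$ \emph{follows} a path $\gamma$ if there are $a,b$ with
$$
d(y,\gamma(a))\le\eps|e|,\qquad d(z,\gamma(b))\le\eps|e|,\qquad |a-b|\le100|e|.
$$

\begin{prop}\label{prop:reduction}
Let $X\subset V$ be $(1000/\eps)$-separated, and let $\mathcal E$ be a set of pairs of distinct points of $X$. Assume that
\begin{enumerate}
\item[(a)] for every $\rho$, a ball of radius $3\eps\rho$ contains the first points of a bounded number of pairs with $|e|\ge\rho$;
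\item[(b)] the pairs following a straight path of length $\ell$ have total length at most $C\ell$.
\end{enumerate}
Then $\sum_{e\in\mathcal E}|e|\le C\,l_{\opt}(X)$.
\end{prop}
\begin{proof}
Join the points of $X$ by geodesics to obtain a path $\Gamma$ of length $L\le3l_{\opt}(X)$ whose ends are at distance $\diam X$. We regard $\Gamma$ as a continuous curve. For an arc $I$ of $\Gamma$, let $\ch(I)$ be the distance between its ends.

\smallskip
\emph{Step 1: straight paths.} We define nested partitions of $\Gamma$ into arcs of \emph{size} $r$, where $r$ is a power of $2$. The size of $\Gamma$ is the largest $r\le\diam X$. Each arc of size $2r\ge2$ is cut at vertices into the maximal possible number of arcs with $\ch\ge r$, and these have size $r$. By maximality, every vertex of such an arc is at distance less than $r$ from one of its ends. Thus arcs of size $r$ have $r\le\ch\le2r$ and diameter at most $4r$. Arcs of size $1$ are edges.

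Let $g(I)\ge1$ be the sum of $\ch$ over the children of $I$, divided by $\ch(I)$. For a descendant $I'$ of $I$, let $\pi(I,I')$ be the product of $g$ over the arcs from $I$ down to the parent of $I'$. If descendants $I'$ partition $I$, then by induction
\begin{equation}\label{eq:weights}
\ch(I)=\sum\ch(I')/\pi(I,I').
\end{equation}
Declare $\Gamma$ \emph{special}. Going down from a special arc $I$, call an arc \emph{terminal} if it is the first which either has size $1$ or has children $I'$ with $\pi(I,I')>1+\eps$. Children of terminal arcs are special. If $W$ is the sum of $\ch$ over special arcs, then \eqref{eq:weights} gives $W\le W/(1+\eps)+L$. Hence $W\le CL$.

For a special $I$, let $\gamma_I$ be obtained by replacing its terminal arcs by geodesics. By \eqref{eq:weights}, an arc $I'$ between $I$ and a terminal arc is replaced by a path of length at most $(1+\eps)\ch(I')$. Given $\lambda$, use such arcs of size $r\in[\lambda,2\lambda)$ and subdivide the geodesics of larger terminal arcs; if $I$ has size less than $r$, use one piece. This shows that $\gamma_I$ is straight. By (b), the pairs following some $\gamma_I$ have total length at most $CL$.

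\smallskip
\emph{Step 2: bent pairs.} Let $\Phi(r)$ be the infimum of the sum of diameters over partitions of $\Gamma$ into arcs of diameter at most $r$. Let $\Psi(r)$ be the same infimum over finite covers of the image of $\Gamma$ by arbitrary subsets of diameter at most $r$. Both functions are non-increasing, with values in $[0,L]$.

Put $\kappa=\eps/100$. Fix a power of two $\rho\le\diam X$, and consider only pairs $e=(y,z)$ with $\rho\le|e|<2\rho$. Choose a time $t_e$ with $\Gamma(t_e)=y$, and let $A_e$ be the maximal arc around $t_e$ which stays in $B(y,10\rho)$. Take a partition realizing $\Phi(\kappa\rho)$ up to an error $\rho$, and let $S(A)$ be the sum of diameters of its members contained in an arc $A$. By (a), at most $C(1+S(A)/\rho)$ pairs have $t_e\in A$.

Call $e$ \emph{bent} if $S(A_e)\ge\diam A_e+\kappa\rho$. Since $\diam A_e\le20\rho$, merging the members contained in $A_e$ then saves at least $(S(A_e)+\rho)/C$. The union of these arcs is covered by two subfamilies, each consisting of disjoint arcs. So the bent pairs have total length at most
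\begin{equation}\label{eq:bent}
C\bigl(\Phi(\kappa\rho)-\Phi(20\rho)+\rho\bigr).
\end{equation}

Take a power of two $r\in(\eps\rho/16,\eps\rho/8]$. Consider the pairs which are not bent and for which $A_e$ contains a given end of a special arc $I$ of size at least $r$. Their arcs are covered by two of them and satisfy $S(A_e)\le21\rho$, so the number of these pairs is bounded. Summing over $\rho\le C\ch(I)$ and over $I$, we get total length at most $CW$. We discard these pairs and the bent ones. For the remaining pairs both ends of $A_e$ are at distance $10\rho$ from $y$. Therefore $S(A_e)\ge(20-3\kappa)\rho$ and $\diam A_e\ge(20-4\kappa)\rho$.

\smallskip
\emph{Step 3: forks.} Call a remaining pair a \emph{fork} if $d(z,A_e)>\eps\rho/2$. Take a cover realizing $\Psi(\kappa\rho)$ up to an error $\rho$. Define a measure $\mu$ by putting mass $\diam U$ at one point of each member $U$. The $\kappa\rho$-neighbourhood of any arc has measure at least the diameter of this arc. Apply this to $A_e$ and to an arc going from $z$ to distance $\eps\rho/4$. For a fork we get
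$$\mu\bigl(B(y,(10+\kappa)\rho)\bigr)\ge(20+21\kappa)\rho.$$
Merging the members with mass in this ball saves at least $17\kappa\rho$.

Choose a maximal $30\rho$-separated set $Y$ of first points of forks. Divide its $40\rho$-neighbourhood into sets $W_y$, $y\in Y$, according to the nearest point. Inside $W_y$ we can save either $17\kappa\rho$ as above, or $\mu(W_y)-81\rho$ by merging everything. The larger saving is at least $\mu(W_y)/C$. The balls of radius $\eps\rho$ around first points of forks have measure at least $\eps\rho/4$, and they have bounded overlap by (a). So the forks have total length at most
\begin{equation}\label{eq:forks}
C\sum_{y\in Y}\mu(W_y)\le C\bigl(\Psi(\kappa\rho)-\Psi(81\rho)+\rho\bigr).
\end{equation}
The sums of \eqref{eq:bent} and \eqref{eq:forks} over $\rho$ telescope and are at most $CL$.

\smallskip
\emph{Step 4: the other pairs.} For any other pair, all arcs of size $r$ meeting $A_e$ have the same smallest special arc $I$ containing them. Their ends lie on $\gamma_I$, and both $y$ and $z$ are within $4r+\eps\rho/2\le\eps|e|$ of such ends. The corresponding portion of $\gamma_I$ stays in $B(y,11\rho)$. Cut $\gamma_I$ into pieces with $\lambda=30\rho$, unless it is shorter than this. The portion has length at most $23\rho$ in each piece, so it meets at most two pieces. Hence $e$ follows $\gamma_I$, and it was counted in Step 1.
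\end{proof}

\section{Heights}\label{sec:heights}

Choose a base point in each part of $\mathcal P(D_j)$, and let $x^j$ be the base point of the part containing $x$. The \emph{chords} of $(x,j)$ are the pairs $(x^j,v)$ with $v\in\Hub(x^j,H_j)$.

We define a rooted tree of \emph{heights}, of depth at most $m$. A height $P$ has a function $h_P:V\to\mathbb R$ and a level of birth. For each level $l$, starting from its birth, it has a set $A_l(P)\subset V$ of vertices where it is \emph{alive}, and $A_{l+1}(P)\subset A_l(P)$. The root has $h_P=0$ and is always alive everywhere.

A height of depth $s\ge1$ \emph{serves} a chord $(u,v)$ if $|h_P(u)-h_P(v)|\ge\eta_sd(u,v)/4$. It is \emph{needed} at $(x,l)$ if it serves a chord of $(x,l)$ which none of its proper ancestors serves. The root serves nothing.

Let $P$ have depth $s-1<m$. Its children are created in stages $n=1,2,\dots$. At a vertex $x$, stage $n$ starts at a level $S_n(x)$ and finishes at a level $F_n(x)$. These levels depend on $P$ and may be infinite. We begin with $S_1=0$.
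\begin{itemize}
\item Let $U\in\mathcal P(D_j)$ contain a vertex with $S_n=j$, and let $u$ be its base point. For each $v\in\Hub(u,H_j)$ and each sign, a child of stage $n$ is born at level $j$, with function
$$h_P\pm\eta_s\,d(v,\cdot).$$
It is alive at $x$ at level $l\ge j$ if $x\in U$, $S_n(x)=j$, and it is needed at $(x,l')$ for all $j<l'\le l$.
\item $F_n(x)$ is the first level after $S_n(x)$ at which no child of stage $n$ is alive at $x$.
\item $S_{n+1}(x)$ is the least $j$ such that $F_n\le j$ on $B(x,R_j)$.
\end{itemize}
Thus $S_n<F_n\le S_{n+1}$ whenever $S_n$ is finite. If $P'$ is a descendant of a height $P$ of depth $s$, then $h_{P'}-h_P$ is $2\eta_{s+1}$-Lipschitz. Say that a height is \emph{near} $(x,l)$ if it is alive at level $l$ somewhere in $B(x,D_l)$.

\begin{lemma}\label{le:heights}
\begin{enumerate}
\item If $d(x,y)\le R_j/2$ and $S_n(x)\le j$, then $S_n(y)\le j+1$. If moreover $S_n(x)=j$, then $|S_n(y)-j|\le1$.
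\item At most $4kn_0$ children of a given height are near $(x,l)$.
\item If a height and all its ancestors of positive depth are near $(x,l)$ and were born before level $l$, then its depth is less than $m$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The first claim holds because $B(y,R_{j+1})\subset B(x,R_j)$. The second follows by exchanging $x$ and $y$.

(2) If stage $n$ has started by level $l$ at some vertex of $B(x,D_l)$, then all earlier stages have finished on this ball. So the children in question belong to one stage. By (1) they have at most two levels of birth. For each of these there are at most $n_0$ parts, and at most $2k$ children for each part.

(3) Each of these heights is needed at some $(y,l)$ with $y\in B(x,D_l)$. The corresponding chords are distinct, and there are at most $kn_0$ chords available.
\end{proof}

Enumerate the children of each height once and for all. The \emph{list} of $(x,j)$ is the sequence $P_0,\dots,P_r$ in which $P_0$ is the root and $P_s$ is the first child of $P_{s-1}$ that is alive at level $j$ somewhere in $B(x,b_j)$. The list ends when there is no such child.

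\section{Walls}\label{sec:walls}

A wall will be a set $\{\ph\ge0\}$, where $\ph$ differs from a height by a function with small Lipschitz constant. We modify $\ph$ at finer and finer scales. Each modification first flattens the wall where this is possible, and then uses the room gained to round it to one of boundedly many local shapes.

\subsection{Labels and admissible functions}
A \emph{label} consists of a level $j_0<J$, a \emph{type} $i\in\{1,\dots,n_2\}$, and the list $P_0,\dots,P_r$ of some $(x,j_0)$. Its \emph{levels} are $j_0,j_0+2,j_0+4,\dots$, up to $J$. For a fixed label we write $h_s=h_{P_s}$ and $c_s=c_{s,i}$.

Define the \emph{rank} by $r_{j_0}\equiv r$ and, at later levels of the label, by
$$
r_j(x)=\max\{s:\ d(x,A_j(P_t))\le10\,i\,b_j\text{ for all }t\le s\}.
$$
The rank of an edge is the smaller of the ranks of its ends. Since the sets $A_j$ decrease,
\begin{equation}\label{eq:buffer}
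r_j(x)\ge s\quad\Longrightarrow\quad r_l\ge s\text{ on }B(x,b_l)\text{ for all levels }l<j\text{ of the label}.
\end{equation}

A function $\ph:V\to\mathbb R$ is \emph{admissible} at level $j$ if for every oriented edge $xy$, of rank $s$,
$$
\ph(y)-\ph(x)\ge h_s(y)-h_s(x)-
\begin{cases}c_s,&|\ph(x)|\le w_j/2,\\ 2c_s,&\text{otherwise.}\end{cases}
$$
Such a function is $3$-Lipschitz. On an edge of rank $s$, the function $\ph-h_s$ changes by at most $2c_s$, and
\begin{equation}\label{eq:lower}
\ph-h_{s'}\text{ changes by at most }c_{s'}/(2C_1)\text{ for every }s'<s.
\end{equation}
A \emph{history} is a sequence $\ph_{j_0},\ph_{j_0+2},\dots,\ph_j$ of functions, admissible at their levels, with $|\ph_l-\ph_{l-2}|\le2\delta_l$.

\begin{lemma}[Tilt of a wall]\label{le:tilt}
Let $\ph$ be the last function of a history, and let $s\le r$. Suppose that $r_l\ge s$ on $B(x,b_l)$ for all levels $l$ of the history with $b_l\ge d(x,y)$. Then the values of $\ph-h_s$ at $x$ and $y$ differ by at most $\frac52c_sd(x,y)$.
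\end{lemma}
\begin{proof}
Let $l$ be the last such level, or $l=j_0$ if there is none. Along a geodesic from $x$ to $y$ the function $\ph_l-h_s$ changes by at most $2c_sd(x,y)$. If the history continues after $l$, then $d(x,y)>b_{l+2}$, while $|\ph-\ph_l|\le3\delta_{l+2}$.
\end{proof}

\subsection{Moves}
Let $P$ be a height of depth $s$, and let $i$ be a type. A pair $(x,v)$ is \emph{critical} for $(P,i)$ if
$$
\frac{c_{s,i}}{2C_1}\le\frac{|h_P(x)-h_P(v)|}{d(x,v)}\le4c_{s,i}.
$$
For a given $P$, a pair is critical for at most one type. A radius $q$ is \emph{clear} at $x$ if no pair $(x,v)$ with $v\in\Hub(x,q)$ is critical. We call $(x,j)$ \emph{free} for $(P,i)$ if at least half of the $N$ radii $q_j/2,q_j/4,\dots,q_j/2^N$ are clear at $x$.

Fix a label and one of its levels $j>j_0$. Let $Z$ be the set of vertices $z$ such that $r_j$ has a constant value $s$ on $B(z,b_j)$, and $(x,j)$ is free for $(P_s,i)$ for some $x\in B(z,w_j)$. A \emph{move} of level $j$ carries a real value from one vertex to another. There are two kinds.

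An \emph{edge move} along an edge $xy$ of rank $s$ is the map
$$v\mapsto v+h_s(y)-h_s(x)-\theta(v).$$
For $|v|\le w_j$ we put $\theta(v)=c_s/C_1$ if $x\in Z$, and $\theta(v)=c_s$ otherwise. For $|v|\ge2w_j$ we put $\theta(v)=2c_s$. In between, $\theta$ is affine in $|v|$.

A \emph{rounding move} starts at a vertex $z$ with $B(z,w_j/2)\subset Z$. Let $s=r_j(z)$ and $z\in U\in\mathcal P(\sigma_j)$. The move ends at any $y$ with $d(y,U)\le\sigma_j$. It sends $v\ge-w_j/2$ to
$$
h_s(y)+\bigl\lceil\min(v,w_j/2)-h_s(z)\bigr\rceil-\tfrac12c_s\,d(y,U),
$$
where $\lceil\cdot\rceil$ rounds up to a multiple of $c_s\sigma_j/8$. It sends smaller $v$ to $-\infty$.

All moves are non-decreasing maps, and they depend only on the label and the level. Given a function $\ph$, let $\ph'(y)$ be the largest value brought to $y$ by a sequence of edge moves, possibly empty, which starts at some vertex $x$ with the value $\ph(x)$. Every edge move strictly decreases $v-h_r$. So closed walks are useless, and the maximum exists. Define $\ph''$ in the same way, allowing in addition one rounding move at the end.

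\begin{prop}[Walls move little]\label{prop:step}
Let $\ph=\ph_{j-2}$ be the last function of a history. Then $\ph''$ is admissible at level $j$, and $\ph\le\ph''\le\ph+\delta_j$.
\end{prop}
\begin{proof}
We omit the index $j$ on the scales. The main point is the inequality $\ph'\le\ph+\delta/2$. Suppose that it fails.

If $\ph'(y)>\ph(y)$, then $\ph'(y)$ is the image of $\ph'(x)$ under an edge move from a neighbour $x$. Tracing back, we find a walk $(x_t)$ such that each value $v_t=\ph'(x_t)$ is moved to the next one, and the \emph{gain} $v_t-\ph(x_t)$ goes from $0$ to more than $\delta/2$, staying in $[0,\delta]$.

Call a time \emph{productive} if $x_t\in Z$ and $|v_t|<2w$. Call it \emph{losing} if $2w\le|v_t|\le w_{j-2}/4$. Compare the move at time $t$, along an edge of rank $s'$, with the admissibility of $\ph$ and with \eqref{eq:lower}. The gain increases by at most $c_{s'}$ at a productive time, decreases by at least $c_{s'}$ at a losing time, and does not increase at other times. So we may assume that the first and the last steps are productive.

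\smallskip
\emph{Step 1: ranks.} Let $s$ be the maximal rank of a vertex of the walk. We claim that all its vertices in $Z$ have rank $s$. Suppose that one has smaller rank, and take the vertex $y$ of rank $s$ nearest to it in time. These two vertices are more than $b$ apart. The $b$ edges between them which are next to $y$ have ranks $s'<s$ at level $j$, but ranks at least $s$ at level $j-2$, by \eqref{eq:buffer}. By \eqref{eq:lower} the gain drops by at least $c_*/(2C_1)$ on each of them, hence by more than $\delta$ in total. This is impossible.

Put $h=h_s$ and $c=c_s$. Every step of the walk increases $h-\ph'$ by at least $c/C_1$. If $x_t\in Z$, we obtain for every $t'$
\begin{equation}\label{eq:qg}
\frac c{C_1}|t-t'|\le\bigl|(h-\ph')(x_t)-(h-\ph')(x_{t'})\bigr|\le3c\,d(x_t,x_{t'}).
\end{equation}
For $d(x_t,x_{t'})\le b$ the right inequality comes from edge moves along a geodesic, in both directions. For larger distances it follows from Lemma \ref{le:tilt} and \eqref{eq:buffer}, since both gains are at most $\delta$.

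\smallskip
\emph{Step 2: one radius.} Fix one of the $N$ radii $q$, and put $\tau=cq/(10C_1)$. A \emph{stretch} is a maximal interval of times with $|v_t|\le\tau$. Let $Y$ be the vertex set of a stretch. Consider a productive time $t$ in it such that $q$ is clear at some $x\in B(x_t,w)$.

Suppose that $B(x,q)$ misses $\Sigma(Y)$. By Lemma \ref{le:hubs}, the stretch contains a vertex $x_{t'}\in\Hub(x,q)$. Since $d(x_t,x_{t'})\ge q/2$ and $|v_t-v_{t'}|\le2\tau$, inequality \eqref{eq:qg} gives
$$
\frac{0.6\,c}{C_1}\le\frac{|h(x_t)-h(x_{t'})|}{d(x_t,x_{t'})}\le3.4\,c.
$$
As $d(x,x_t)\le w$, the pair $(x,x_{t'})$ is critical, a contradiction. So $x_t$ is within $2q$ of $\Sigma(Y)$. By \eqref{eq:qg}, the stretch contains at most $13(k+1)C_1q$ such times $t$.

\smallskip
\emph{Step 3: all radii.} An \emph{excursion} is a maximal interval of times with $|v_t|\ge2w$. Let $\ell_E$ be the number of losing times in an excursion $E$. Consecutive stretches containing productive times are separated by an excursion on which $|v_t|$ exceeds $\tau$. For such an excursion $\ell_E\ge\tau/4$, that is, $q\le40C_1\ell_E/c$. The radii form a geometric progression, so those satisfying this inequality have sum at most $80C_1\ell_E/c$.

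Let $n_+$ and $n_-$ be the numbers of productive and of losing times. Each productive time is counted in Step 2 for at least $N/2$ radii. Hence
$$
\frac N2\,n_+\le13(k+1)C_1\Bigl(q_j+\frac{80C_1}c\,n_-\Bigr).
$$
By the choice of $N$ we have $n_+\le q_j+n_-$. The final gain is therefore at most $c(n_+-n_-)\le q_j<\delta/2$. This contradiction proves that $\ph'\le\ph+\delta/2$.

\smallskip
\emph{Step 4: rounding.} Consider a rounding move from $z\in U$ to $y$, applied to $\ph'(z)$. Now let $h$ and $c$ correspond to the rank of $z$. If $\ph'(z)>3w/4$ or $\ph'(z)<-w/2$, the result is less than $\ph'(y)$, because $\ph'$ is $3$-Lipschitz. Otherwise a geodesic from $z$ to $y$ lies in $Z\cap\{|\ph'|\le w\}$. Along it $\ph'-h$ changes by at most $(C_0+1)\sigma c/C_1\le c\sigma/8$. The result is then at most
\begin{equation}\label{eq:tent}
\ph'(y)+\tfrac14c\sigma-\tfrac12c\,d(y,U).
\end{equation}
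In particular $\ph''\le\ph'+\sigma\le\ph+\delta$.

Let $xy$ be an edge. If $\ph''(x)=\ph'(x)$, the inequality required for admissibility follows from the edge move along $xy$. Otherwise $\ph''(x)$ comes from a rounding move, and $d(x,U)\le\sigma/2$ by \eqref{eq:tent}. The move from the same vertex to $y$ gives $\ph''(y)-\ph''(x)\ge h(y)-h(x)-c/2$.
\end{proof}

\begin{definition}
A \emph{wall} is a label together with a function $\ph_{j_0}$ admissible at level $j_0$. Its history is defined by $\ph_j=\ph_{j-2}''$. The last function $\ph_*$ of this history is the \emph{final function}. The \emph{trace} of the wall on a set $B$ is $B\cap\{\ph_*\ge0\}$.
\end{definition}

Proposition \ref{prop:step} gives, at every level $j$ of the wall,
\begin{equation}\label{eq:final}
\ph_j\le\ph_*\le\ph_j+2\delta_{j+2}.
\end{equation}

\subsection{Merging of walls}
Edge moves can carry values far away. Nevertheless, walls which have been made equal on a ball stay equal on a smaller ball.

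\begin{lemma}[Locality]\label{le:local}
Let $j$ be a level of a wall, and let $\rho_{j+1}\le\rho\le\sigma_j$. Suppose that $r_j=s$ on $B=B(x,\rho)$, and that $\ph_j-h_s$ changes by at most $c_s/2$ on every edge of $B$. Then the restriction of $\ph_*$ to $B(x,\rho/4)$ is determined by $j$, the type, $P_s$, and the restriction of $\ph_j$ to $B$.
\end{lemma}
\begin{proof}
The value $\ph_*(y)$ is a maximum over sequences of moves of levels $j+2,j+4,\dots$ which end at $y$ and start from a value of $\ph_j$. Later ranks on $B$ are at most $s$. So the listed data determine all moves starting in $B(x,\rho/2)$. It is enough to show that, for $y\in B(x,\rho/4)$, sequences which visit the complement of $B(x,\rho/2)$ do not matter. Put
$$
\beta=\ph_j+2\delta_{j+2}-\tfrac12c_s\max\bigl(\rho/2-d(x,\cdot),0\bigr).
$$
This function is admissible at level $j$. Near $x$ this follows from our assumption. Elsewhere note that Step 4 above gives the inequality with $c_s$ whenever $|\ph_j|\le w_j$; we impose the same stronger condition on initial functions, and those used below satisfy it. Replacing $\ph_j$ by $\beta$ we get a history. Continue it by the same moves to a final function $\beta_*\le\beta+2\delta_{j+2}$.

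When a sequence of moves for $\ph_j$ visits a vertex $u\notin B(x,\rho/2)$, its value is at most $\ph_*(u)\le\beta(u)$, by \eqref{eq:final}. Since moves are monotone, its value at $y$ is at most
$$
\beta_*(y)\le\ph_j(y)+4\delta_{j+2}-c_s\rho/8<\ph_j(y).\qedhere
$$
\end{proof}

Call a type $i$ \emph{good} for $(x,j)$ if the following holds for every height $P$ which, together with all its ancestors, is near $(x,j)$:
$$
(x,j)\text{ is free for }(P,i),\qquad\bigl|d(x,A_j(P))-10\,i\,b_j\bigr|>2b_j.
$$
A good type exists. Indeed, there are at most $n_1$ such heights by Lemma \ref{le:heights}(2). For each of them, a given radius fails to be clear for at most $k$ types. So the first condition excludes at most $2k$ types, and the second at most one.

\begin{lemma}[Old walls have few traces]\label{le:traces}
Let $i$ be good for $(x,j)$. The walls of type $i$ which have $j$ as a non-initial level have a bounded number of distinct traces on $B(x,\sigma_j/4)$.
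\end{lemma}
\begin{proof}
Take such a wall whose trace is neither empty nor the whole ball. Put $s=r_j(x)$, $h=h_s$, $c=c_s$ and $\ph'=\ph_{j-2}'$. There are at most $n_1$ possibilities for $P_s$. Since $i$ is good, $r_j=s$ on $B(x,2b_j)$, and $B(x,w_j)\subset Z$. Since $\ph_*$ changes sign on the ball, $|\ph'(x)|\le2\sigma_j$.

For $y\in B(x,\sigma_j)$, the rounding move from $y$ to itself does not decrease $\ph'(y)$. Hence
$$
\ph_j(y)=h(y)+\max_U\bigl(t_U-\tfrac12c\,d(y,U)\bigr),\qquad t_U=\max_{z\in U}\lceil\ph'(z)-h(z)\rceil,
$$
where $U$ ranges over the parts of $\mathcal P(\sigma_j)$ within distance $\sigma_j$ of $y$. At most $n_0$ parts occur for all these $y$ together. Each $t_U$ is a multiple of $c\sigma_j/8$ with $|t_U+h(x)|\le3\sigma_j$. So there are boundedly many possibilities for $\ph_j$ on $B(x,\sigma_j)$.

By \eqref{eq:tent}, a maximizing part has $d(y,U)\le\sigma_j/2$. Therefore $\ph_j-h$ changes by at most $c/2$ on the edges of this ball, and Lemma \ref{le:local} applies.
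\end{proof}

\section{Construction of the order}\label{sec:order}

We define nested partitions of $V$ into \emph{cells} of levels $0,\dots,J$. The only cell of level $0$ is $V$.

Let $Q$ be a cell of level $j<J$. Choose $x_Q\in Q$ and a type $i$ which is good for $(x_Q,j)$. Form a label from $j$, $i$ and the list $P_0,\dots,P_r$ of $(x_Q,j)$. The \emph{walls of $Q$} have this label and the initial functions
\begin{equation}\label{eq:initial}
h_r-\frac{c_r}2\min\bigl(d(\cdot,U),\rho_{j+1}\bigr)-\frac{n\,c_r\rho_{j+1}}{100},\qquad U\in\mathcal P(\rho_{j+1})\cup\{\emptyset\},\quad n\in\mathbb Z.
\end{equation}
They differ from $h_r$ by $(c_r/2)$-Lipschitz functions.

To $y\in Q$ associate the set of walls of $Q$ with $\ph_*(y)\ge0$. The children of $Q$ are the classes of vertices with the same associated set. We order the children by any linear extension of the inclusion of these sets. Cells of level $J$ are ordered arbitrarily inside. This defines an order $T$ on $V$ for which every cell is an interval.

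\begin{lemma}[Diameter and multiplicity of cells]\label{le:cells}
Cells of level $j$ have diameter at most $(C_0+1)\rho_j$. A ball of radius $\rho_j/4$ meets a bounded number of them.
\end{lemma}
\begin{proof}
We may assume that $j\ge1$. Let $y,y'$ lie in one cell of level $j$. By \eqref{eq:final}, every initial function of its parent takes at $y$ and $y'$ values differing by at most $c_r\rho_j/50$. Otherwise a wall with a suitable $n$ would separate them. Using $U=\emptyset$ and the part $U$ containing $y$, we get $d(y',U)<\rho_j$. This proves the first claim.

Let $B=B(x,\rho_j/4)$. Consider the walls of all cells of levels less than $j$ which meet $B$. Vertices of $B$ not separated by these walls lie in one cell of level $j$. So it is enough to bound the number of their traces on $B$. We may fix the type and the parity of the initial level. Let $l<j$ be the last initial level which occurs, and let $Q$ be a corresponding cell.

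Since $B\subset B(x_Q,\sigma_l/4)$, the walls with initial level less than $l$ have boundedly many traces by Lemma \ref{le:traces}.

The walls with initial level $l$ have at most $n_1$ different lists. For each list, the functions \eqref{eq:initial} with a given $n$ have at most $n_0+1$ restrictions to $B(x,\rho_{l+1})$. Only boundedly many $n$ give a trace different from $\emptyset$ and $B$. Lemma \ref{le:local} with $\rho=\rho_{l+1}$ completes the proof.
\end{proof}

Fix from now on an $(R_J/\eps)$-separated set $X\subset V$. A \emph{jump} is a pair of points of $X$ which are consecutive in $X$ with respect to $T$.

\begin{corol}\label{cor:a}
The jumps satisfy condition (a) of Proposition \ref{prop:reduction}.
\end{corol}
\begin{proof}
We may assume that $R_J/\eps\le\rho\le\diam G$. Take the first level with $(C_0+1)\rho_j<\rho$. A cell of this level is an interval of diameter less than $\rho$, so at most one jump of length at least $\rho$ starts in it. A ball of radius $3\eps\rho$ meets boundedly many such cells.
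\end{proof}

\section{Jumps along a straight path}\label{sec:jumps}

Fix a straight path $\gamma$ of length $\ell$; note that $\ell\le2\diam G<\lambda_0$. Times $t\in[0,\ell]$ are integers. A \emph{place} of level $j\le J$ is an interval $[a\lambda_j,(a+1)\lambda_j)$ with $a\in\mathbb Z$. We write $I_j(t)$ for the place of level $j$ containing $t$. A place is \emph{inner} if it is contained in $[0,\ell]$. All trees below consist of inner places.

Let $P$ be a height of depth $s\ge1$. Extend $h_P\circ\gamma$ to a $1$-Lipschitz function on $\mathbb R$. Apply Lemma \ref{le:stops} in some inner place, with $\Lambda=K^{10}$ and $\theta=c_*\Lambda^{-2}$. Each resulting tree has a slope $\alpha$ such that
\begin{equation}\label{eq:slope}
\bigl|h_P(\gamma(t'))-h_P(\gamma(t))-\alpha(t'-t)\bigr|\le c_*|t'-t|
\end{equation}
whenever $I_j(t)$ is in the tree and $\lambda_{j+2}\le|t'-t|\le\lambda_j$. The tree is \emph{steep} for $P$ if $|\alpha|\ge\eta_s/20$, and \emph{flat} otherwise.

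A tree is \emph{$P$-horizontal} if it is contained in a flat tree for $P$ and in a flat tree for each ancestor of $P$ of positive depth. For the root, every tree is horizontal and $\alpha=0$.

\subsection{Heights are rarely renewed}
Let $P$ have depth $s-1<m$, and write $S_n(t)=S_n(\gamma(t))$ for its stages. A \emph{start} of stage $n$ is a place of the form $I_{S_n(t)}(t)$.

\begin{lemma}\label{le:starts}
The starts which belong to a $P$-horizontal tree $\Omega$ have total length at most $C$ times the length of its top.
\end{lemma}
\begin{proof}
We first define exceptional times in an inner place $I$ of level $j$. Cut $\gamma$ into pieces with $\lambda=\lambda_j$. For $t\in I$, let $Y$ be a piece containing $t$, and let $I'$ be the $\Lambda$-adic interval of length $\lambda_{j+1}$ containing $t$. Put $x=\gamma(t)$. Call $t$ \emph{exceptional} in each of the following cases.
\begin{enumerate}
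\item[(i)] $I'$ is not contained in $Y$, or $x$ is within $2H_j$ of $\Sigma(Y)$, or $x$ is within $2H_{j+1}$ of $\Sigma(\gamma(I'))$.
\item[(ii)] For some $v\in\Hub(x^j,H_j)$ on $Y$, the quotients
$$\frac{d(v,\gamma(t'))-d(v,x)}{t'-t},\qquad t'\in I'\setminus\{t\},$$
are neither all at least $1/2$ nor all at most $-1/2$.
\end{enumerate}
A path spends time at most $2r+1$ plus its defect in a ball of radius $r$. Using straightness with $\lambda_j$ and with $\lambda_{j+1}$, we see that (i) holds for at most $|I|/12$ times.

For (ii), let $v=\gamma(t_v)$. The function $|t-t_v|-d(v,\gamma(t))$ is monotone on each side of $t_v$, and on $Y$ it is at most $5\eps\lambda_j$. By the Hardy--Littlewood maximal inequality, $v$ makes at most $C\eps\lambda_j$ further times exceptional. The number of relevant hubs is at most $kn_0(\lambda_j/D_j+1)$, which does not depend on $\eps$. So for small $\eps$ at most $|I|/6$ times are exceptional altogether.

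\smallskip
We claim: \emph{if $j=S_n(t)$, $S_{n+1}(t)<\infty$, and $I_l(t)\in\Omega$ for all $j\le l<S_{n+1}(t)$, then $t$ is exceptional in $I_j(t)$.}

Suppose not. By Lemma \ref{le:hubs} there is $v\in\Hub(x^j,H_j)$ on $Y$. Let $P'$ be the child of stage $n$, alive at $x$ at level $j$, with function $h_P\pm\eta_sd(v,\cdot)$. We choose the sign so that the quotients in (ii), taken with this sign, have the sign of the slope $\alpha$ of $h_P$.

Let $j<l\le S_{n+1}(t)$. By Lemma \ref{le:hubs} again, $(x,l)$ has a chord $(x^l,\gamma(t'))$ with $t'\in I'$. Put $u=|t'-t|$. Then $H_l/2\le u\le\lambda_{j+1}$, and $u/2\le d(x,\gamma(t'))\le u$ since (ii) fails. Also $d(x,x^l)\le C_0D_l\le c_*u$. Inequality \eqref{eq:slope} applies, with a level between $j$ and $l-1$, to $P$ and its ancestors. As their trees are flat, none of them serves this chord. On the other hand, $h_{P'}$ changes along the chord by at least $(\eta_s/2-2c_*)u$, so $P'$ serves it. Thus $P'$ is alive at $x$ at level $S_{n+1}(t)$. This contradicts $F_n\le S_{n+1}$ and proves the claim.

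\smallskip
Let $j_\Omega$ be the level of the top of $\Omega$. The starts in its first two levels contribute at most twice the length of the top. Let $n_*$ be the first stage with a start in $\Omega$ at a later level. By Lemma \ref{le:heights}(1), $S_n>j_\Omega$ on the whole top for all $n\ge n_*$.

Let $E_n$ be the union of the starts of stage $n$ in $\Omega$. By the same lemma, a time lies in at most three of them. If $t\in E_{n+1}$ and $n\ge n_*$, this lemma also shows that $t$ satisfies the hypothesis of the claim. Hence $|E_{n+1}|\le\frac36|E_n|$, and we sum a geometric series.
\end{proof}

\subsection{Marked places}
We mark places by a recursive procedure. Its input is a height $P$ of depth less than $m$ and a $P$-horizontal tree $\Omega$.
\begin{enumerate}
\item Mark the top of $\Omega$ and all starts for $P$ in $\Omega$.
\item Let $I$ be a place marked in (1), of level $l$. \emph{Treat} each child $P'$ of $P$ which is near $(\gamma(t),l+1)$ for some $t\in I$, as follows.
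\begin{enumerate}
\item For $t\in I$, let $o(t)$ be the least $j>l$ with $d(\gamma(t),A_j(P'))>R_j$. Mark $I_{o(t)}(t)$ if $o(t)\le J$.
\item Mark the stops of $h_{P'}\circ\gamma$ in $I$.
\item If $P'$ has depth less than $m$, run the procedure on $(P',\Omega\cap\Omega')$ for each resulting flat tree $\Omega'$ whose top is in $\Omega$.
\end{enumerate}
\end{enumerate}
We run the procedure for the root and the tree of all places in each maximal inner place. We also mark the places of length at most $\ell$ which meet $[0,\ell]$ but are not inner.

The marked places have total length at most $C\ell$. Indeed, (1) is controlled by Lemma \ref{le:starts}. For each $I$, boundedly many children are treated, by Lemma \ref{le:heights}(2). On a place $I_{o(t)}(t)$ the function $o$ differs from $o(t)$ by at most $1$, so (a) contributes at most $3|I|$. Lemma \ref{le:stops} controls (b) and the tops of the trees in (c). Finally, the recursion has depth at most $m$.

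\begin{lemma}[A common steep height]\label{le:common}
Let $j_1\le j_2\le J-2$. Suppose that $I_j(t)$ is inner and unmarked for $j_1-2\le j\le j_2+2$. Then there is a height $P$ such that these places lie in a steep tree for $P$, and $P$ is in the list of $(x,j)$ whenever $j_1\le j\le j_2$ and $d(x,\gamma(t))\le b_j/2$.
\end{lemma}
\begin{proof}
Suppose that the procedure was run on $(P,\Omega)$, that $\Omega$ contains our places, and that $P$ is in all the lists in question. This is true for the root. Let $I=I_l(t)$ be the last place above ours which was marked in step (1) of this run, so that $l\le j_1-3$. Let $n$ be the last stage with $S_n(t)\le j_2+2$. Then $S_n(t)\le l$.

Take $(x,j)$ as in the statement. Say that a child of $P$ is \emph{seen} if it is alive at level $j$ somewhere in $B(x,b_j)$. By Lemma \ref{le:heights}(1), a seen child has stage at most $n$, and hence was born by level $l+1$. Therefore it was treated at $I$.

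For a treated child $P'$, either $o(t)<j_1$ or $o(t)>j_2+2$. In the first case it is not seen. In the second it is seen, since $d(\gamma(t),A_{j+1}(P'))\le R_{j+1}$. So the set of seen children does not depend on $(x,j)$. This set is not empty. Indeed, $S_{n+1}(t)>j+1$, so $F_n(y)>j+1$ for some $y\in B(\gamma(t),R_{j+1})$, while $S_n(y)\le l+1$.

Thus all the lists continue with the same child $P'$, which was born before level $j_1$. By Lemma \ref{le:heights}(3) its depth is less than $m$. Our places are not stops for $P'$, so they lie in one of its trees. If this tree is steep, we are done. If it is flat, we repeat the argument for $P'$. The depth grows at each repetition, so we end with a steep tree.
\end{proof}

\begin{prop}\label{prop:b}
The jumps which follow $\gamma$ have total length at most $C\ell$.
\end{prop}
\begin{proof}
For each such jump $e=(y,z)$ fix $a,b$ as in the definition of following. Then $|e|/2\le|a-b|\le100|e|$, and in particular $|e|\le2\ell$. Say that $e$ \emph{covers} the times in the middle third between $a$ and $b$. It covers at least $|e|/10$ times. So it is enough to show that the number of jumps covering $t$ is at most $C$ times one plus the number of marked places containing $t$.

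By Corollary \ref{cor:a}, for every $\rho$ boundedly many jumps with $\rho\le|e|<2\rho$ cover $t$. We may therefore ignore a bounded number of levels around each marked place, around the level of $\ell$, and around $J$. It remains to take $j_1,j_2$ as in Lemma \ref{le:common} and to bound the number of jumps covering $t$ with
$$\lambda_{j_2-1}\le|e|\le\lambda_{j_1+1}.$$
Let $P$ be given by that lemma, let $s$ be its depth, and put $h=h_P$.

The ends of these jumps lie in $B(\gamma(t),\rho_{j_1}/4)$. This ball meets boundedly many cells of level $j_1$, and at most one jump leaves each cell. So we may consider only jumps with both ends in one such cell $Q$. Let $p$ be a vertex of $Q$ nearest to $\gamma(t)$. Let $j\in[j_1,j_2]$ be the last level with $d(p,\gamma(t))\le\rho_j$. If $j<j_2$, our jumps have $101|e|>\rho_{j+1}$. So in all cases only boundedly many of them are shorter than $\lambda_j$.

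Let $|e|\ge\lambda_j$. We show that $p$ lies strictly between $y$ and $z$ in the order. At most one jump has this property, so this will finish the proof. By \eqref{eq:slope} and steepness, $h(y)-h(p)$ and $h(z)-h(p)$ have opposite signs and absolute values at least $\eta_s|e|/200$. Let $u$ be either end of $e$. Then
$$\eta_s\lambda_j/200\le d(u,p)\le102|e|.$$
The last cell $Q'$ containing both $u$ and $p$ has a level in $[j_1,j)$. Since $p\in Q'$, Lemma \ref{le:common} shows that its list contains $P$. The list of $(p,j)$ also contains $P$. So $P$ and its ancestors are alive at level $j$ within distance $b_j$ of $p$. As $d(u,p)>b_j$, Lemma \ref{le:tilt} applies to $p$, $u$ and every wall of $Q'$. It shows that $\ph_*(u)-\ph_*(p)$ differs from $h(u)-h(p)$ by at most $255c_{s,1}|e|$, which is less than $\eta_s|e|/200$.

Hence, for all walls of $Q'$, the difference $\ph_*(u)-\ph_*(p)$ has the sign of $h(u)-h(p)$. By the definition of the order, $u<_Tp$ if this sign is negative, and $u>_Tp$ if it is positive.
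\end{proof}

\section{Classes of graphs and virtually free groups}\label{sec:final}

\begin{thm}\label{thm:main}
Let $M$ be the vertex set of a connected graph of treewidth at most $k$, with a shortest path metric given by positive edge lengths. Then there is an order $T$ with $\OR_{M,T}(n)\le C(k)$ for all $n$.
\end{thm}
\begin{proof}
We may assume that $k\ge2$. First let the graph be finite. The number $R_J/\eps=K^{40}/\eps$ depends only on $k$. Rescale so that all edges are longer than this number, and round their lengths up to integers. This changes the rescaled distances by a factor at most $2$. Subdivide the edges into unit edges. The resulting graph $G$ has treewidth at most $k$.

Let $T$ be the order of Section \ref{sec:order}. For $X\subset M$, the jumps satisfy the assumptions of Proposition \ref{prop:reduction}, by Corollary \ref{cor:a} and Proposition \ref{prop:b}. So $l_T(X)\le C\,l_{\opt}(X)$.

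If the graph is infinite, the distances in any finite subset of $M$ are realized up to a factor $2$ in a finite connected subgraph. A bound on the order ratio function which can be achieved on every finite subset can be achieved on the whole space, by compactness \cite[Lemma 2.15]{EM1}.
\end{proof}

\begin{thm}\label{thm:classes}
For a class $\mathcal F$ of finite graphs the following are equivalent.
\begin{enumerate}
\item There is a constant $C$ such that every component of a graph in $\mathcal F$, with any positive edge lengths, has an order with $\OR\le C$.
\item The graphs in $\mathcal F$ have uniformly bounded treewidth.
\end{enumerate}
If $\mathcal F$ is minor-closed, these conditions hold if and only if some planar graph is not in $\mathcal F$.
\end{thm}
\begin{proof}
Theorem \ref{thm:main} gives $(2)\Rightarrow(1)$. By Robertson and Seymour \cite{RS}, a class has unbounded treewidth if and only if every planar graph is a minor of one of its members. This proves the last claim.

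Suppose that (2) fails. Then for each $n$, a component of some graph in $\mathcal F$ has the $n\times n$ grid as a minor. Give very small lengths to the edges inside the branch sets, length $1$ to the edges representing edges of the grid, and very large lengths to the others. Choosing one vertex in each branch set, we get a $2$-bi-Lipschitz copy of the grid. By \cite{HKL}, every order on the grid has ratio at least ${\rm Const}\,(\log n/\log\log n)^{1/6}$ on some subset. So (1) fails.
\end{proof}

\begin{corol}\label{cor:groups}
A finitely generated group is virtually free if and only if there is a constant $C$ such that its Cayley graph, with any edge lengths bounded away from zero, has an order on its vertices with $\OR\le C$.
\end{corol}
\begin{proof}
A Cayley graph has finite treewidth exactly when the group is virtually free \cite{KL}. A graph of infinite treewidth has finite subgraphs of arbitrarily large treewidth \cite{Th}. Apply Theorem \ref{thm:main} in the first case, and the choice of lengths from the previous proof in the second.
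\end{proof}

Our constant $C(k)$ grows very fast, while the lower bound coming from grids is a power of $\log k$. What is the growth of the optimal constant? In particular, is it bounded by a power of $\log k$?

\end{document}
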